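\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
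\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[0-cycles on rationally connected varieties]
{The local-global sequence for 0-cycles on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Key words}: zero-cycles, weak approximation, Brauer--Manin
obstruction, rationally connected varieties, Prym varieties, Selmer groups}

\begin{abstract}
Assume that Tate--Shafarevich groups of abelian varieties over number fields
are finite. We prove that the local-global sequence $(E)$ for Chow groups of
0-cycles is exact for every rationally connected variety over a number field,
as conjectured by Colliot-Th\'el\`ene, Sansuc, Kato and Saito. The same holds
for fibrations in such varieties over a curve. No hypothesis on rational
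points is made.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{The local-global sequence}
Let $X$ be a smooth projective geometrically integral variety over a number
field $k$, and write $X_v=X\otimes_kk_v$. Let $CH_0'(X_v)$ be $CH_0(X_v)$ if
$v$ is finite, and its quotient by the norms from $\bar k_v$ otherwise. Put
$\widehat M=\varprojlim_nM/nM$. The Brauer--Manin pairing gives a complex
$$\widehat{CH_0(X)}\to\prod_v\widehat{CH_0'(X_v)}\to\Hom(\Br(X),\Q/\Z).
\leqno(E)$$
Its exactness was conjectured by Colliot-Th\'el\`ene and Sansuc \cite{CTS81}
for rational surfaces, and by Kato and Saito \cite{KaS} and
Colliot-Th\'el\`ene \cite{CT95} in general; see \cite{Wi} for this
formulation. The conjecture predicts when a 0-cycle of degree $1$ exists. It
also predicts which families of local rational equivalence classes are
global, including classes that no Brauer group detects.

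\subsection*{Earlier work}
For curves, exactness follows from the hypothesis
\begin{enumerate}
\item[$(\sha)$] \emph{for every abelian variety $A$ over a number field and
every prime $\ell$, the group $\sha(A)[\ell^\infty]$ is finite;}
\end{enumerate}
see \cite{Sa,CT99} and \cite[Remark 1.1]{Wi}. Salberger \cite{Sal} treated
conic bundles over $\PP^1$. Liang \cite{Li} proved $(E)$ for a rationally
connected variety provided that, over every finite extension, its rational
points are dense in the Brauer--Manin set. Harpaz and Wittenberg showed that
$(E)$ passes from rationally connected fibres to the total space of a
fibration over a curve satisfying $(E)$ \cite{HW16}, and proved it for
homogeneous spaces of linear groups \cite{HW20}. These results do not reach,
for instance, a general cubic surface. Over global function fields, Tian and
Xu \cite{TX} recently proved a cohomological form of the conjecture for
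separably rationally connected varieties with a regular model.

\subsection*{Main results}
We show that the hypothesis used for curves suffices for all rationally
connected varieties.

\begin{thmA}
Assume $(\sha)$. Let $X$ be a smooth projective variety over a number field
which is rationally connected, or which has a morphism onto a curve with
rationally connected generic fibre. Then $(E)$ is exact for $X$.
\end{thmA}

This is deduced from the following statement.

\begin{thmB}
Assume $(\sha)$. Let $X$ be a smooth projective rationally connected variety
over a number field $k$, and let $(x_v)\in\prod_vX(k_v)$ be orthogonal to
$\Br(X)$. Then there is a 0-cycle on $X$ which is rationally equivalent to
$x_v$ over $k_v$ for every place $v$.
\end{thmB}

Write $A_0$ for the subgroup of degree $0$ in $CH_0$.

\begin{cor*}
Assume $(\sha)$, and let $X$ be as in Theorem B. Then the sequence
$$A_0(X)\to\bigoplus_vA_0(X_v)\to\Hom(\Br(X)/\Br(k),\Q/\Z)$$
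is exact, and the Brauer--Manin obstruction is the only obstruction to the
Hasse principle and to weak approximation for 0-cycles of degree $1$ on $X$.
\end{cor*}

\subsection*{The method}
Fix a prime $\ell$. We reduce to the case where $X$ has a point over
$K(a^{1/\ell})$ and a cycle is sought over $K$. We construct two curves
$C_1,C_2$ with an action of $\mu_\ell$, and a correspondence from
$C_1\times C_2$ to $X$ which is invariant under the diagonal action. The
curve $C_1$ maps to $X$, and $C_2$ parametrizes sums of deformations of this
map. Divisors on any simultaneous twist of the two curves then give 0-cycles
on $X$. We produce such divisors, with prescribed local behaviour, by making
Selmer groups one-dimensional.

The last step is a form of Swinnerton-Dyer's method \cite{SD}, in the version
of Harpaz and Skorobogatov \cite{HS}, which uses the twisting technique of
Mazur and Rubin \cite{MR}. As in \cite{SD}, for odd $\ell$ it is essential to
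keep $\mu_\ell$ out of the ground field. The closest precedent is the theorem
of Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS} on 0-cycles of
degree $1$ on the surfaces $y^2=f_1(x_1)f_2(x_2)$. Attaching all conjugates of
a curve in order to obtain a geometrically irreducible deformation space is
an idea of Koll\'ar; see \cite{Ko99,KS,KT}.

\subsection*{Organization of the article}
Section \ref{s1} contains preliminaries. The twisting theorem is proved in
\S\ref{s2}, and the two curves are constructed in \S\ref{s3}. Theorems A and B
follow in \S\ref{s4}. We end with some remarks in \S\ref{s5}.

\section{Notation and preliminaries}\label{s1}

\subsection{Conventions}\label{conv}
We assume $(\sha)$ throughout. Fields other than residue fields at finite
places have characteristic zero. We fix a prime $\ell$, put $\mu=\mu_\ell$,
and write $\zeta$ for a primitive $\ell$-th root of unity and $\omega$ for the
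cyclotomic character modulo $\ell$. A number field $K$ is \emph{admissible} if
$\ell=2$ or $[K(\zeta):K]=2$. An \emph{admissible extension} of $K$ is an
admissible field of degree prime to $\ell$ over $K$. The twist of a
$\mu$-variety $Y$ by $\tau\in K^*$ is denoted $Y^\tau$.

Let $X$ be smooth, projective and rationally connected. One integer $m\ge1$
kills $A_0(X_F)$ for all extensions $F$ of the ground field
\cite[Proposition 11]{CT05}. If $F$ is a local field, the map
$X(F)\to CH_0(X_F)$ is locally constant \cite{Ko99}. Over a number field,
$A_0(X_v)=0$ for almost all $v$ \cite{KS}. Recall also that a rational map
between smooth projective varieties induces a map on $CH_0$.

\subsection{Moving 0-cycles}

\begin{lem}\label{move}
Let $Y$ be a smooth quasi-projective geometrically integral variety of
positive dimension over a number field $K$. Let $z$ be an effective 0-cycle of
degree prime to $\ell$, let $\Sigma$ be a finite set of places, and let $Y'$
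be a connected finite \'etale cover of a dense open subset
$Y^\circ\subset Y$. For some $r$ prime to $\ell$, there are closed points of
$Y^\circ$ with connected fibre in $Y'$ which are arbitrarily close to $rz$ in
$(\Sym^{r\deg z}Y)(K_v)$ for all $v\in\Sigma$. They may be required to have a
$K_w$-point in a given nonempty open subset of $Y(K_w)$, for one place
$w\notin\Sigma$.
\end{lem}

\begin{proof}
By Bertini's theorem, choose a smooth geometrically integral curve through the
support of $z$, meeting $Y^\circ$ and the given $w$-adic open set, over which
$Y'$ remains connected. Take $r$ such that $rz$ is very ample on its
compactification. The pairs consisting of a member of $|rz|$ and a point of
$Y'$ above it form an irreducible variety, generically finite over $|rz|$.
Apply Hilbert's irreducibility theorem with weak approximation \cite{Ek}.
\end{proof}

\begin{lem}\label{sylow}
Let $Y$ be geometrically integral over an admissible field $K$, and let $E/K$
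be finite. Over some admissible extension of $K$, linearly disjoint from $E$,
the variety $Y$ has a closed point of $\ell$-power degree.
\end{lem}

\begin{proof}
We may assume that $Y$ is a curve. By Hilbert's theorem, some hyperplane
section has the full symmetric group as Galois group over $E(\zeta)$. In its
splitting field over $K$, take the fixed field of a Sylow $\ell$-subgroup.
\end{proof}

\subsection{Points attached to a subvariety}
Let $\Phi\subset N$ be smooth geometrically integral varieties over a field
$F$, and let $n\ge1$. Over $\bar F$, consider the maximal connected abelian
\'etale cover of $N$ of exponent dividing $n$ which splits over $\Phi$,
together with a section over $\Phi$. This object has no automorphisms, so it
descends to a cover $N^\sharp\to N$ over $F$. By generic base change for
$H^1(-,\Z/n)$, its formation in a family commutes with specialization over a
dense open subset of the base.

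\begin{defn}
A point $b\in N(F)$ is \emph{$n$-attached} to $\Phi$ if it lifts to
$N^\sharp(F)$.
\end{defn}

Let $N_b\to N$ be the analogous cover with $\{b\}$ in place of $\Phi$. The
geometric components of the inverse image of $\Phi$ in $N_b$ correspond
Galois-equivariantly to the points of $N^\sharp$ above $b$. Hence $b$ is
$n$-attached if and only if this inverse image has a geometrically integral
component.

\begin{lem}\label{attach}
\begin{enumerate}
\item Attachment is preserved by field extensions and by morphisms of pairs
$(N,\Phi)$.
\item If a morphism $\A^1\to N$ sends $1$ to $b$ and $0$ into $\Phi$, then $b$
is $n$-attached for all $n$.
\item Let $(N,\Phi)$ be smooth over $F[[s]]$, with nonempty geometrically
integral fibres, and let $b$ be a section. If its special value is
$n$-attached, so is its generic value over $F((s^{1/e}))$ for some $e$.
\item Let $\cV'\subset\cV$ be smooth geometrically integral varieties whose
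geometric $H^1$ and $H^2$ with coefficients in $\Z/n$ vanish. Let $F'$ be an
\'etale $F$-algebra, and let $(N,\Phi)\to(\cV_{F'},\cV'_{F'})$ consist of two
smooth surjections with geometrically integral generic fibres. If
$b\in N(F')$ is $n$-attached and lies over an $F$-point of $\cV$, then the
corresponding point of $\Res_{\cV_{F'}/\cV}N$ is $n$-attached to
$\Res_{\cV'_{F'}/\cV'}\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from the universal property, and (2) from the simple connectedness
of $\A^1_{\bar F}$.

(3) After adjoining some $s^{1/e}$, the cover $N_\eta^\sharp$ of the generic
fibre extends to a finite \'etale cover of $N$, by Abhyankar's lemma and
purity. Its section extends over $\Phi$. So its special fibre receives a map
from the cover $N_0^\sharp$ of the special fibre. Conclude by Hensel's lemma.

(4) Geometrically the two Weil restrictions are fibre products. It suffices to
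show that, over $\bar F$,
$$H^1(N_1\times_\cV N_2,\Z/n)=H^1(N_1,\Z/n)\oplus H^1(N_2,\Z/n)$$
for smooth surjections $N_i\to\cV$ with geometrically integral generic fibres.
Indeed, this formula and the same one over $\cV'$ show that $\sharp$ commutes
with the fibre products.

For such a surjection $p:N\to\cV$ we have $p_*\Z/n=\Z/n$, and hence
$H^1(N,\Z/n)=H^0(\cV,R^1p_*\Z/n)$. Let $O$ be a strictly local ring of $\cV$.
Then $N_O$ is integral and has a section. A class in $H^1(N_O,\Z/n)$ which
vanishes on the geometric generic fibre comes from the fraction field of $O$.
It vanishes on the section, so it is zero. Given a class on
$(N_1\times_\cV N_2)_O$, subtract from it its restrictions to the two factors,
taken along sections. The result vanishes on the geometric generic fibre by
the K\"unneth formula. Thus $R^1p_*$ is additive, as required.
\end{proof}

\section{Simultaneous twists of two Prym varieties}\label{s2}

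In this section $K$ is admissible.

\subsection{Statement}
A \emph{$\mu$-curve} is a smooth projective geometrically integral curve $C$
with a faithful action of $\mu$, together with a point $y\in B(K)$ on the
quotient $\pi:C\to B$. We require that the geometric fixed locus $R$ be
nonempty, and that $\mu$ act by the same character on the tangent lines at all
its points. Then $d=\#R$ is divisible by $\ell$. Let
$\Pi^r\subset\Pic^r_{C/K}$ be the variety of classes of norm $ry$. Thus
$P=\Pi^0$ is the Prym variety, and $\Pi^1$ is a $P$-torsor killed by $\ell$.

Let $\sigma$ be the action of $\zeta$. Put $\theta=\sigma-\sigma^{-1}$ if
$\ell$ is odd, and $\theta=2$ if $\ell=2$. This is an isogeny over $K$ from
$P$ to its quadratic twist $P^\omega$. Its kernel $P^\mu$ consists of classes
$\sum_{r\in R}n_rr-\pi^*D$, and reducing the $n_r$ gives an exact sequence
$$0\to M_0\to P^\mu\to M_1\to0,\qquad M_0=J_B[\ell],\quad
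M_1=\{n\in\F_\ell^R:\textstyle\sum n_r=0\}/\F_\ell .$$
The subgroup $M_0$ is the kernel of the polarization $\varphi_0$ induced by
$J_C$. Factoring $\theta$ through $\varphi_0$ gives a cycle of
$\mu$-equivariant isogenies
$$A_0=P\xrightarrow{\varphi_0}A_1=P^\vee\xrightarrow{\varphi_1}
A_2=P^\omega\xrightarrow{\varphi_2}A_3=P^{\vee\omega}
\xrightarrow{\varphi_3}A_0,$$
with kernels $M_0$, $M_1$, $M_2=M_0\otimes\omega$ and $M_3=M_1\otimes\omega$.
Indices are read modulo $4$, or modulo $2$ if $\ell=2$. The Rosati involution
inverts $\sigma$, so the dual of $\varphi_j$ is $\pm\varphi_{-j}$. Twisting by
$\tau$ does not change the $M_j$.

Let $\alpha\in H^1(K,M_1)$ be the image of the class of the $P^\mu$-torsor
$(\Pi^1)^\mu$. It is the class of $\{n:\sum n_r=1\}/\F_\ell$. For $r\in R$, let
$\kappa_r\in H^1(K(r),M_0)$ be the Kummer class of $\pi(r)-y$.

\begin{defn}\label{general}
Let $C_1,C_2$ be $\mu$-curves with $B_1=\PP^1$, and let
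$E=K(\zeta,R_1,R_2,J_{B_2}[\ell])$. The pair is \emph{general}, with auxiliary
set of places $W$, if the following conditions hold.
\begin{enumerate}
\item[(G1)] Each $d_i$ is at least $7$. It is odd if $\ell$ is odd, and
divisible by $4$ if $\ell=2$. The genus of $B_2$ is at least $5$, and
$\Gal(E/K(\zeta))=\fS_{d_1}\times\fS_{d_2}\times G$. Here $G$ is the
symplectic group of $J_{B_2}[\ell]$ if $\ell$ is odd, and the orthogonal group
of a quadratic refinement of the Weil pairing if $\ell=2$.
\item[(G2)] For distinct $r,r'\in R_2$, the class $\pi(r)-\pi(r')$ is not
divisible by $\ell$ in $J_{B_2}(E)$.
\item[(G3)] $C_1$ has a 0-cycle of degree $1$ over every $K_v$, and $y_2$
lifts to a point $b_2\in C_2(K)$.
\item[(G4)] If $\ell$ is odd, $W$ consists of one finite place $w\nmid\ell$,
inert in $K(\zeta)$. At $w$ the curve $C_1$ has good reduction, with Frobenius
of cycle type $(1,d_1-1)$ on $R_1$. The modules $M_j$ of $C_2$ have no
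invariants over $K_w$, and $R_2$ has a point of degree prime to $\ell$ over
$K_w$.

If $\ell=2$, $W$ is a finite set of odd places. At these places the $P_i$ have
component groups of odd order, and the $C_i$ have equivariant models with
geometrically integral special fibres. Either no quadratic subfield of $E$ is
unramified at all places of $W$, or the only such field is the discriminant
field of $R_1$ and $\rk P_1(K)$ is odd.
\end{enumerate}
For $\ell=2$ we also allow $C_2$, and everything referring to it, to be
omitted.
\end{defn}

\begin{thm}\label{twist}
Let $(C_1,C_2)$ be general, and let $S$ be a finite set of places disjoint from
$W$. For each curve choose one of the following targets:
\begin{enumerate}
\item[(I)] a rational point on $\Pi^1$;
\item[(II)] for a given $j$, a rational point on $A_{j+1}$ with prescribed
classes in the groups $A_{j+1}(K_v)/\varphi_jA_j(K_v)$, $v\in S$.
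\end{enumerate}
There is $\tau\in K^*$, an $\ell$-th power at the places of $S$, such that both
targets are attained after twisting by $\tau$. Moreover every $K$-point of
$\Pic_{C_i^\tau/K}$ is the class of a divisor over $K$.
\end{thm}

\subsection{Local conditions}\label{local}
Write $L_{j,v}\subset H^1(K_v,M_j)$ for the Kummer image of $\varphi_j$. It is
the annihilator of $L_{-j,v}$. When $j=-j$, the groups $H^1(K_v,M_j)$ carry
quadratic forms which refine the local pairings and satisfy global
reciprocity, and for which the Kummer images of all twists are isotropic.

For odd $\ell$ this form is the cup square. Let $\ell=2$. Symmetric line
bundles inducing $\varphi_j$ correspond to quadratic refinements of the Weil
pairing on $A_j[2]/M_j=M_{j+1}$ \cite[\S3]{PR11}. Invariant refinements exist
by (G1): on $M_1$, take half the cardinality of a subset. So $\varphi_j$ comes
from a symmetric line bundle over $K$, and its theta group provides the form
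\cite[\S4]{PR12}. The automorphism $-1$ acts on the theta group through an
invariant character of $M_j$, hence trivially. Therefore the form does not
change under twisting.

Let $\fp\nmid\ell$ be a prime of good reduction with Frobenius $\gamma$.
Evaluation at $\gamma$ identifies $H^1_{\rm ur}(K_\fp,M_j)$ with the
coinvariants $(M_j)_\gamma$. Suppose that $\ell\nmid v_\fp(\tau)$. The twisted
condition $L_j'$ is the kernel of the map to
$H^1(K_\fp,A_j^\tau[\ell^\infty])$. The inertia invariants of
$A_j^\tau[\ell^\infty]$ form the group $A_j^\mu$, which is an extension of
$M_{j+1}$ by $M_j$. It follows that
\begin{equation}\label{link}
L_j'\cap H^1_{\rm ur}(K_\fp,M_j)=
\operatorname{im}\bigl(M_{j+1}^\gamma\to(M_j)_\gamma\bigr).
\end{equation}
We call $\fp$ \emph{active} for $M_j$ if $(M_j)_\gamma$ is a line and the
intersection \eqref{link} is zero.

We shall use the following types of $\gamma$. For odd $\ell$ they all have
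$\omega(\gamma)=-1$. Type $c$ is used only for $C_2$.
$$\begin{array}{c|c|c|l}
\text{type}&\text{cycles on }R,\ \ell\text{ odd}&
\text{cycles on }R,\ \ell=2&\text{action on }M_0\\ \hline
a&(1,1,d-2)&(1,2,d-3)&\text{no eigenvalue }\pm1\\
a'&(d)&(d)&\text{no eigenvalue }\pm1\\
b&(1,d-1)&(1,d-1)&\text{no eigenvalue }\pm1\\
c&(1,1,d-2)&(1,d-1)&\dim M_0^\gamma=1
\end{array}$$
For odd $\ell$, the required similitudes of $M_0$ are sums of $2\times2$ blocks
with characteristic polynomial $t^2-t-1$, with one block
$\operatorname{diag}(1,-1)$ in type $c$. For $\ell=2$, decompose $M_0$ into
anisotropic planes and at most one four-dimensional space of minus type. Use
elements of orders $3$ and $5$ on these, with a reflection on one plane in type
$c$. We call $\gamma$ \emph{neutral} if $\omega(\gamma)=1$, its cycle type is
$(1,d-1)$, and $M_0^\gamma=0$. Then all the groups $H^1(K_\fp,M_j)$ vanish. For
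$\ell=2$ this is type $b$.

If $\gamma$ fixes a point of $R$, then as a $\gamma$-module $M_1$ is the space
of functions of sum zero on the other points. For a $d$-cycle, the invariants
of $\F_\ell^R/\F_\ell$ are spanned by $i\mapsto i$, which has sum zero. Hence
$\alpha(\gamma)\ne0$ exactly in type $a'$. From \eqref{link} we obtain the
following facts.
\begin{itemize}
\item Types $a$ and $a'$ are active for $M_1$. For odd $\ell$, type $b$ is
active for $M_3$. These three types do not affect $M_0$ or $M_2$.
\item For $\ell=2$, type $c$ is active for $M_0$ and does not affect $M_1$.
\item For odd $\ell$, type $c$ is active for $M_2$. Let $r,r'$ be the two fixed
points. Then $M_1^\gamma$ is spanned by $r-r'$. So $\fp$ is active for $M_0$ if
$\kappa_r(\gamma)=\kappa_{r'}(\gamma)$ in $(M_0)_\gamma$, and otherwise the
condition on $M_0$ is unchanged.
\end{itemize}
In all these cases $L_j'$ does not depend on the choice of $\tau$. Indeed, if
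$j=-j$ and $H^1(K_\fp,M_j)\ne0$, this group is a hyperbolic plane, and it has
exactly two isotropic lines. If $j\ne-j$, it has dimension at most $1$, and
\eqref{link} and duality determine $L_j'$.

We may therefore \emph{select} such primes one after another, replacing the
unramified conditions by the $L_j'$, before choosing $\tau$. Write $\Sel_j$ for
the Selmer group of $M_j$ at a given stage.

\begin{lem}\label{step}
Select a new prime $\fp$ which is active for $M_j$.
\begin{enumerate}
\item If evaluation at $\gamma$ is nonzero on $\Sel_j$, then $\Sel_j$ is
replaced by the kernel of the evaluation. If $j\neq-j$, then $\Sel_{-j}$ is
unchanged.
\item Otherwise $\Sel_{-j}$ is replaced by the group with no condition at
$\fp$, whose dimension is larger by $1$. If $j\neq-j$, then $\Sel_j$ is
unchanged.
\end{enumerate}
\end{lem}

\begin{proof}
By Poitou--Tate duality, dropping the condition at $\fp$ leaves $\Sel_{-j}$
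unchanged in case (1), and adds one dimension in case (2). This proves the
lemma, except for (2) when $j=-j$. In that case the enlarged group maps onto a
ramified line in $H^1(K_\fp,M_j)$. The line is isotropic by reciprocity, so it
is $L_j'$.
\end{proof}

\begin{lem}\label{cheb}
Choose a type for each curve, and finite subspaces of the groups $H^1(K,M_j)$
of both curves. There are infinitely many primes of these types at which the
evaluations on these subspaces are any prescribed linear maps. The only
constraint is that the classes $\alpha$ take the values forced by the types. In
type $c$ one may also prescribe $\kappa_r(\gamma)$ at the fixed points $r$.
\end{lem}

\begin{proof}
The classes in question lie in the groups $H^1(K(\zeta),M)$, where $M$ is one
of three non-isomorphic absolutely simple $\Gal(E/K(\zeta))$-modules. We have
$H^1(G,M_0)=0$: use the centre if $\ell$ is odd, and \cite{Po} if $\ell=2$.
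Also $H^1(\fS_d,M_1)=\F_\ell\alpha$. For odd $\ell$ this follows from Shapiro's
lemma and the vanishing of $H^1$ and $H^2$ of symmetric groups with
coefficients in $\F_\ell$; for $\ell=2$ see \cite[Proposition 8.4]{Mo}. So the
kernel of restriction to $E$ is spanned by the classes $\alpha$.

Consider the map $r\mapsto\kappa_r$ from $\F_\ell^{R_2}$ to the quotient of
$H^1(E,M_0)$ by its $\fS_{d_2}$-invariants. Suppose that its kernel is not
contained in the constants. Then the kernel contains all functions of sum zero.
These have no trivial quotient, so all $\kappa_r$ agree over $E$, contrary to
(G2). Thus any two of the $\kappa_r$ are independent modulo classes coming from
$K(\zeta)$.

Independent equivariant homomorphisms from $\Gal(\bar K/E)$ to an absolutely
simple module are jointly surjective. The images in powers of our three modules
are independent of each other, since different direct factors of the Galois
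group act on them. We may thus multiply any $\gamma$ of the chosen types by an
element of $\Gal(\bar K/E)$ so as to obtain the prescribed values. Apply
Chebotarev's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{twist}}
Let $\Sigma$ consist of $S$, the places above $\ell\infty$, and the places of
bad reduction not in $W$. Primes are selected outside $\Sigma\cup W$, with one
exception in Step 3. When a prime is selected for the sake of one curve, we give
it type $b$ for the other.

\smallskip\noindent\emph{Step 1: a distinguished class $\beta$ for each curve.}
For target (I), put $\beta=\alpha$. It lies in $\Sel_1$ by (G3).

For target (II), let $u_v\in L_{j,v}$ be the prescribed class for $v\in S$, and
put $u_v=0$ for $v\in W$. On the group obtained from $\Sel_{-j}$ by dropping
the conditions at $S\cup W$, consider the linear form
$t\mapsto\sum_v\langle u_v,t_v\rangle$. It vanishes on $\Sel_{-j}$, and on
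$\alpha$ if $-j=1$. By Lemma \ref{cheb}, select a prime of type $a$, $b$ or
$c$, active for $M_{-j}$, at which evaluation is this form. By Poitou--Tate
duality, there is a class $\beta\in H^1(K,M_j)$ with components $u_v$ which is
ramified at this prime and satisfies all the other local conditions. It lies in
the new $\Sel_j$ by Lemma \ref{step}(2).

At every later prime we require $\beta(\gamma)=0$, so that $\beta$ remains a
Selmer class. At later primes of type $c$ we also require $\kappa_r(\gamma)=0$
for one fixed point $r$. For target (II) we next select one prime of type $a'$.
This removes $\alpha$ from $\Sel_1$ permanently. From now on, Lemma \ref{cheb}
allows us to give a nonzero value to any Selmer class outside $\F_\ell\beta$.

\smallskip\noindent\emph{Step 2: the modules $M_0$ and $M_2$.}
Using primes of type $c$ which are active for $M_0$, we reduce $\Sel_0$ to its
intersection with $\F_\ell\beta$. For odd $\ell$ we then do the same for
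$\Sel_2$, using primes of type $c$ with
$\kappa_r(\gamma)=0\ne\kappa_{r'}(\gamma)$. These leave $\Sel_0$ unchanged.

\smallskip\noindent\emph{Step 3: the modules $M_1$ and $M_3$.}
Let $t_i$ be the dimension of $(\bigoplus_j\Sel_j)/\F_\ell\beta$ for $C_i$. If
$t_i>0$, a suitable prime of type $a$ or $b$ lowers it by $1$. For $\ell=2$
this does not affect the other curve, and we reach $t_1=t_2=0$.

For odd $\ell$, every prime of type $a$ or $b$ changes both $t_1$ and $t_2$ by
$\pm1$. The two effects can be chosen independently, except that a $t_i$ equal
to zero must rise. So we reach $t_1=t_2=0$ provided that $t_1\equiv t_2\pmod2$.
If the parities differ, we first select the place $w$ of (G4). All local
cohomology of the modules of $C_2$ vanishes there, so $t_2$ is unchanged. For
$C_1$ it is a prime of type $b$ at which $\beta$ vanishes, so $t_1$ changes by
$\pm1$.

\smallskip\noindent\emph{Step 4: the choice of $\tau$.}
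Let $E'$ be the maximal abelian extension of $K$ of exponent $\ell$ which is
unramified outside $\Sigma$. Let $g\in\Gal(E'/K)$ be the product of the
Frobenius elements of the selected primes. We claim that $g$ and all neutral
elements act trivially on $E\cap E'$.

For odd $\ell$ we have $E\cap E'=K$ by (G1). For $\ell=2$, by (G4) we need only
consider the discriminant field of $R_1$, with $\rk P_1(K)$ odd. The principal
polarization of $P_1$ comes from a line bundle over $K$, so the Cassels--Tate
pairing is alternating. Hence $\dim\Sel_1$ was odd for $C_1$ at the start, and
it is now $1$. The number of primes of type $a$ or $a'$ for $C_1$ is therefore
even. These are exactly the primes whose Frobenius is an odd permutation of
$R_1$. This proves the claim.

Select one more prime, neutral for both curves, with Frobenius $g^{-1}$ in
$E'$. By class field theory there is $\tau\in K^*$ which is an $\ell$-th power
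at $\Sigma$, and whose valuation is $1$ modulo $\ell$ at the selected primes and
$0$ modulo $\ell$ elsewhere. At unselected places outside $\Sigma$ the local
conditions are the unramified ones before and after twisting. For places of $W$
this follows from (G4). Thus, for each curve,
$$\bigoplus_j\Sel^{\varphi_j}(A_j^\tau)=\F_\ell\beta .$$

\smallskip\noindent\emph{Step 5: the groups $\sha_j=\sha(A_j^\tau)[\ell^\infty]$
vanish.}
Suppose that $\ell$ is odd. The composite of the four isogenies is $\theta^2$,
a uniformizer of $O=\Z_\ell[\zeta+\zeta^{-1}]$. Its kernel on $\sha_j$ has
order at most $\ell$, so $\sha_j$ is a cyclic $O$-module. Let $j\in\{0,2\}$ be
such that $\Sel_j=0$. Then $\varphi_j$ maps $\sha_j$ injectively to its dual
$\sha_{j+1}$. The Cassels--Tate pairing on $\sha_j$ is therefore nondegenerate.
It is antisymmetric \cite{PS}, and $O$ is self-adjoint for it. On a cyclic
module such a pairing is also symmetric, hence zero. So $\sha_j=\sha_{j+1}=0$.
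If $\Sel_{j+2}=0$, the same argument applies to $j+2$. Otherwise
$\Sel_{j+3}=0$, so $\sha_{j+3}$ injects into $\sha_j=0$, and $\sha_{j+2}$
vanishes by duality.

If $\ell=2$, choose $j$ with $\Sel_j=0$. Then $\sha_j$ is a cyclic group with a
nondegenerate pairing. The pairing is alternating because $\varphi_j$ comes
from a line bundle over $K$ \cite{PS}. So $\sha_0=\sha_1=0$.

\smallskip\noindent\emph{Step 6: conclusion.}
By Step 5, $\beta$ is the Kummer class of a rational point. This gives target
(II). For target (I), it suffices to check that $\Pi^{1,\tau}$ is locally
soluble. At $\Sigma$ this is (G3). At unselected places of good reduction, and
at $W$ when $\ell=2$, it follows from Lang's theorem. At $w$, for odd $\ell$,
we have $H^1(K_w,P_2^\mu)=0$. In the remaining cases there is a local point
$r\in R$ with $\pi(r)-y=\ell D$, and $r-\pi^*D$ is a fixed point of $\Pi^1$. It
lies on every twist.

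Finally, $C_i^\tau$ has a divisor of degree $\ell$. It has a local divisor of
degree prime to $\ell$ everywhere, except perhaps at its one prime of type $a'$.
This follows from (G3) at $\Sigma$, from the fixed points at the selected
primes and at $w$, and from the Lang--Weil estimates elsewhere. The obstruction
in $\Br(K)$ to representing a rational divisor class by a divisor is thus
supported at one place at most. Hence it vanishes. \qed

\subsection{Two consequences}
By an \emph{invariant correspondence} $\Gamma$ from $C_1\times C_2$ to $X$ we
mean a composite of $\mu$-equivariant rational maps and correspondences between
smooth projective varieties, with trivial action on $X$. It induces bilinear
maps $\Pic(C_1^\tau)\times\Pic(C_2^\tau)\to CH_0(X)$ for all $\tau$. Over a
field in which $\tau$ is an $\ell$-th power, these agree with the untwisted map.

\begin{prop}\label{cycles}
Let $X$ be smooth, projective and rationally connected over $K$. Let
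$(C_1,C_2)$ and $S$ be as in Theorem \ref{twist}, let $\Gamma$ be an invariant
correspondence, and let $c_v\in C_1(K_v)$ for $v\in S$. Then
$(\Gamma(c_v,b_2))_{v\in S}$ lies in the image of
$$CH_0(X)\otimes\Z_{(\ell)}\to\prod_{v\in S}CH_0(X_v)\otimes\Z_{(\ell)}.$$
\end{prop}

\begin{proof}
Put $G_i^0=\prod_{v\in S}P_i(K_v)$. For $j\ge0$, let $G_i^j\subset G_i^0$ be the
image of $\prod_{v\in S}A_{-j}(K_v)$ under the composite of $j$ successive
isogenies. Let $G_1^{-1}$ be generated by $G_1^0$ and $(c_v)$, and let
$G_2^{-1}$ be generated by $G_2^0$ and $(b_2)$. We show by descending induction
on $j+k$ that $\Gamma(G_1^j,G_2^k)$ consists of global classes.

If $j$ or $k$ is large, these classes are of degree $0$ and divisible by a large
power of $\ell$. They vanish by \S\ref{conv}. In general, let $u_1\in G_1^j$ and
$u_2\in G_2^k$. Theorem \ref{twist} gives $\tau$ and divisors $U_i$ on
$C_i^\tau$ with
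$$U_1\equiv u_1\bmod G_1^{j+1},\qquad U_2\equiv u_2\bmod G_2^{k+1}.$$
Here target (I) is used for the index $-1$, and target (II) for the other
indices. The class $\Gamma(U_1,U_2)$ is global. Its difference with
$\Gamma(u_1,u_2)$ is global by the induction hypothesis.
\end{proof}

\begin{lem}\label{odd}
Let $\ell=2$, and suppose that $C_1$ alone is general. Then $P_1$ has odd rank
over an extension $K'/K$ of degree $1$ or $3$, linearly disjoint from $K(R_1)$.
\end{lem}

\begin{proof}
By Steps 4 and 5 above, some twist $P_1^\tau$ has rank $1$. We may assume that
$\tau$ is not a square. Cubic algebras of discriminant $\tau$ form a rational
family, so there is a cubic field $K'$ of discriminant $\tau$ having a place of
degree one above every place of bad reduction. It is linearly disjoint from
$K(R_1)$, since $\fS_{d_1}$ has no subgroup of index $3$.

Apply \cite[Theorem 1.6]{DD}, with $p=3$, to the Brauer relation of $\fS_3$.
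Under $(\sha)$ it says that
$$\rk P_1(K)+\rk P_1(K(\sqrt\tau))+\rk P_1(K')$$
has the parity of the $3$-adic valuation of the corresponding quotient of
products of local Tamagawa factors. Places of good reduction contribute $1$ to
this quotient. So do the others, since their decomposition groups are cyclic.
Hence $\rk P_1(K')\equiv\rk P_1^\tau(K)\pmod2$.
\end{proof}

\section{From rationally connected varieties to pairs of curves}\label{s3}

\subsection{The setting}\label{setting}
In this section $X$ is a smooth projective rationally connected variety over
$\Q$, of dimension at least $3$, with points everywhere locally. We assume that
$\Br(\overline X)=0$ and that $\Pic(\overline X)$ is a permutation module.

There is a universal torsor $\cT\to X$. Its structure group $Q$ is a
quasi-trivial torus with cocharacter group $H_2(X(\mathbb C),\Z)$; this group is
torsion-free because $\Br(\overline X)=0$. Since $X(\mathbb C)$ is simply
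connected, the homotopy sequence shows that $\cT(\mathbb C)$ is $2$-connected.

We use the following results on rational curves.
\begin{enumerate}
\item[(R1)] Rational curves generate $H_2(X(\mathbb C),\Z)$
\cite[Corollary 1.8]{TX}. By smoothing combs \cite[II.7]{Ko96}, so do the very
free curves through a general point.
\item[(R2)] For a geometric point $x_0$, there is a component $\mathcal W$ of
the space of very free maps $\PP^1\to X$ based at $x_0$ whose evaluation at a
second point is smooth and surjective, with geometrically integral generic fibre
\cite[Proposition 3.2]{TX}.
\item[(R3)] Through a finite \'etale subscheme of $X_F$ there passes a
geometrically irreducible family of very free rational curves. For subschemes
of bounded degree of the reductions of $X$ over sufficiently large finite
fields, there is such a curve defined over the finite field
\cite[Theorems 2 and 16]{KS}. Its degree is bounded, since it is found by the
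Lang--Weil estimates in a bounded family.
\end{enumerate}
By (R1) and (R2) there are a dense open subset $X^\circ\subset X$ and a finite
\'etale cover $X'\to X^\circ$ with the following property. The fibre over a
geometric point $x_0$ parametrizes very free curves based at $x_0$, whose classes
generate $H_2$, and one of which lies in a component $\mathcal W$ as in (R2).

Let $S$ be a finite set of places of $\Q$, containing $\infty$ and $\ell$,
outside which all these data have good reduction. We take it so large that, for
$p\notin S$, we have $A_0(X_p)=0$, the variety $X^\circ$ has two points over
$\F_p$, and (R3) applies in characteristic $p$ to subschemes of degree at most
$\ell+1$. We also write $S$ for the set of places above $S$ in any number field.

Let $K$ be admissible. Let $a\in K^*$ be an $\ell$-th power at the places of $S$,
but not in $K$. Put
$$Z=\{z^\ell=a\}\subset\A^1_K,\qquad V=\Res_{Z/K}X,\qquad
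\widetilde V=\Res_{Z/K}\cT .$$
The aim of this section is the following result.

\begin{prop}\label{main}
Let $x\in V(K)$, and let $c_v\in Z(K_v)$ for $v\in S$. There is an element of
$CH_0(X_K)\otimes\Z_{(\ell)}$ whose image over $K_v$ is $[x(c_v)]$ for all
$v\in S$.
\end{prop}

We fix a lift $\tilde x\in\widetilde V(K)$ of $x$ which is integral at every
place where $a$ is not an $\ell$-th power. This is possible because $Q$ is
quasi-trivial and ideal class groups are generated by primes of degree one.

\subsection{Affine lines on the universal torsor}
A \emph{thread} over a field $F\supset K$ is a morphism $\rho:\A^1_F\to\cT$ with
$\rho|_Z=\tilde x$, whose projection $\bar\rho:\PP^1_F\to X$ has two properties.
First, $H^1(\bar\rho^*T_X(-Z))=0$. Second, in the open subscheme of
$\Hom(\PP^1,X)$ defined by this vanishing, the geometric component containing
$\bar\rho$ maps onto $V$ with geometrically integral generic fibre.

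\begin{lem}\label{threads}
There is a $K$-scheme of finite type $\Theta$, parametrizing threads, which
contains a geometrically integral subvariety. It has a point over every finite
extension of a completion $K_v$ in which $a$ is not an $\ell$-th power.
\end{lem}

\begin{proof}
Let $F$ be either such a local field, or a pseudo-algebraically closed regular
extension of $K$. It suffices to construct a thread over $F$ of degree bounded
independently of $F$. Let $L$ be the field $F[z]/(z^\ell-a)$.

Choose $x_0\in X^\circ(F)$ different from $x$, and a lift
$\tilde x_0\in\cT(F)$. In the local case take both integral, with $x_0\ne x$
after reduction. By (R3) there is a very free map $g:\PP^1_L\to X$ with
$g(\infty)=x_0$ and $g(0)=x$, whose class is a cocharacter $\lambda$ of $Q$
defined over $F$. In the local case we obtain $g$ by lifting, over the integers
of $L$, a curve defined over the residue field of $F$. Lift $g$ to $\cT$ over
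$\PP^1\setminus\{1\}$, with value $\tilde x_0$ at $\infty$. Let $\tilde x'$ be
its value at $0$.

Let $\Spec F'$ be the fibre of $X'$ over $x_0$. The classes of the corresponding
curves define a surjection $\varrho:\Res_{F'/F}\Gm\to Q$ whose kernel is a
torus. We can write
$$\tilde x'=\varrho(q)\tilde x,\qquad q\in(F'\otimes_FL)^*.$$
Indeed, torsors under tori are trivial over pseudo-algebraically closed fields.
In the local case all the data are integral and $F'/F$ is unramified, so Lang's
theorem applies. Choose a general monic polynomial $p\in F'[z]$ of degree
$\ell+1$ with $p|_Z=q$. Its norm to $F[z]$ is separable and prime to $z^\ell-a$.

Blow up $\PP^1\times\A^1_t$ at the points of the fibre $t=0$ lying in $Z$ or in
the zero set of this norm. The function $w=(z^\ell-a)/t$ is a coordinate on the
exceptional curve over $Z$. The fibre at $t=0$ is a comb. Map its handle to
$x_0$, the tooth over $Z$ by $g$, and the other teeth by the curves parametrized
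by $\Spec F'$. The pull-back of $T_X(-Z-\infty)$ to the comb has no $H^1$. Let
$\mathcal D$ be the space of triples $(p,t,f)$, where $f$ is a map on the fibre
at $t$ with $f|_Z=x$ and $f(\infty)=x_0$. At our comb, $\mathcal D$ is smooth
over the space of pairs $(p,t)$.

The curves have genus $0$. So, near the comb, $f^*\cT$ has a unique rational
section $\varepsilon$ with divisor $\lambda\{w=1\}+\varrho\{p=0\}$ and with value
$\tilde x_0$ at $\infty$. On the comb, $\varepsilon|_Z=\tilde x'$. For $t\ne0$,
the section
$$\lambda(1-w)^{-1}\varrho(p)^{-1}\varepsilon$$
is regular on $\A^1$. Its restriction to $Z$ is
$\varrho(p|_Z)^{-1}\varepsilon|_Z$. This restriction is defined also for $t=0$,
and equals $\tilde x$ at our comb. Varying $p$ alone shows that it is a
submersion to the fibre of $\widetilde V$ over $x$. Hence the locus where it
equals $\tilde x$ is smooth over $\A^1_t$ at the comb. The $F$-points of this
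locus are dense near the comb. One with $t\ne0$ gives a morphism
$\rho:\A^1\to\cT$ of bounded degree, with $\rho|_Z=\tilde x$ and
$H^1(\bar\rho^*T_X(-Z))=0$.

It remains to examine the component $M$ of $\bar\rho$, over $\bar F$. At least
$\ell$ teeth of the comb belong to $\mathcal W$. All teeth are free, so we may
move their attaching points without changing the component of the smoothings.
Move $\ell$ teeth from $\mathcal W$ to the points of $Z$, and let them vary in
$\mathcal W$. In the relative $\Hom$ scheme of the corresponding blow-up, these
combs lie in one component $U$ of the locus where $H^1(f^*T_X(-Z))=0$. It is
smooth over $\A^1\times V$, and equals $\Gm\times M$ away from $t=0$. Since
$\mathcal W^\ell\to V$ is surjective, so is $M\to V$, by openness. The generic
fibre of $U\to V$ is smooth and connected, and receives a map from the
geometrically integral generic fibre of $\mathcal W^\ell\to V$. So it is
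geometrically integral, and the same follows for $M$.
\end{proof}

\subsection{Gluing cyclic covers}
Put $\nu=\ell$ if $\ell$ is odd, and $\nu=4$ if $\ell=2$. Let $F\supset K$, and
let $h\in F[u]$ be monic and separable, of degree divisible by $\nu$. Let $C_h$
be the $\mu$-curve $y^\ell=ah(u)$. Its fibre over $u=\infty$ is identified with
$Z$.

The open subscheme of $\Hom(C_h,X)$ where $H^1(f^*T_X(-Z))=0$ is smooth over
$V$. For a geometrically irreducible component $\cM$ of $\Hom(\PP^1,X)_F$, let
$\Phi$ be the set of maps $g\circ u$, with $g\in\cM$, which lie in this open
subscheme. If $\Phi$ is nonempty, let $N$ be the component containing it. Then
$N$ is geometrically integral and $\mu$-stable, and $\Phi$ is a component of
$N^\mu$. We call $(h,\cM)$ \emph{full} if the evaluations $N\to V$ and
$\Phi\to X$ are surjective with geometrically integral generic fibres. Put
$\widetilde N=N\times_V\widetilde V$ and $\widetilde\Phi=\Phi\times_X\cT$.

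\begin{defn}
A \emph{curve of level $n$} over $F$ is a full pair $(h,\cM)$ together with a map
$f\in N(F)$ such that $f|_Z=x$ and $(f,\tilde x)\in\widetilde N(F)$ is
$n$-attached to $\widetilde\Phi$.
\end{defn}

\begin{lem}\label{tooth}
A thread over $F$ gives a curve over $F$, with $h=u^\nu-1$, which is of level $n$
for all $n$.
\end{lem}

\begin{proof}
Consider the maps $\phi_s=u^{-\nu}+sy/u^{\nu/\ell}:C_h\to\PP^1$, for
$s\in\A^1$. They satisfy $\phi_s|_Z=sz$, and $\phi_0$ is invariant. The bundle
$(\bar\rho\phi_s)^*T_X$ is a sum of line bundles of degree at least $\ell\nu$,
so the required $H^1$ vanishes. Let $\cM$ be the component of
$\bar\rho(u^{-\nu})$. The family $(\bar\rho\phi_s,\rho\phi_s|_Z)$ is an affine
line in $\widetilde N$ joining $(\bar\rho\phi_1,\tilde x)$ to $\widetilde\Phi$.
Lemma \ref{attach}(2) gives the attachment.

Composition with $\phi_1$ maps the component of $\bar\rho$ to $N$, over $V$.
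Composition with $\phi_0$ maps it to $\Phi$, over $X$. So the pair is full.
\end{proof}

\begin{lem}\label{glue}
Let $(h_j,\cM_j,f_j)$ be finitely many curves of level $n$, over finite
extensions $F_j$ of $F$. Choose generators $p_j$ of $F_j/F$ with distinct minimal
polynomials. Put $d_j=\deg h_j$ and $d=\sum[F_j:F]d_j$. Let $h_s\in F[s][u]$ be
monic of degree $d$ in $u$, with
$$h_s\equiv\prod_jN_{F_j/F}\Bigl(s^{d_j}h_j\bigl((u-p_j)/s\bigr)\Bigr)
\pmod{s^{d+1}}.$$
Then there is a component $\cM$ over $F$, of degree $\sum[F_j:F]\deg\cM_j$, such
that $(h_s,\cM)$ is full over $F(s)$. Over some field $F((s^{1/e}))$ this pair
underlies a curve of level $n$.
\end{lem}

\begin{proof}
Put $O=F[[s]]$. Blow up $\PP^1_O$ at the points $p_j$ of the special fibre, and
normalize in $C_{h_s}$. The special fibre of the resulting nodal curve
$\mathcal C$ is the union of $Z\times\PP^1$ and the curves $C_{h_j}$. The latter
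are attached to $Z\times\{p_j\}$ along their fibres at infinity.

Consider the maps on this fibre which are constant on each geometric component of
$Z\times\PP^1$ and belong to $N_j$ on $C_{h_j}$. They form an open subscheme
$N_0$ of its $\Hom$ scheme, and $H^1(f^*T_X(-Z))=0$ on $N_0$. Geometrically,
$N_0$ is the fibre product over $V$ of all conjugates of the $N_j$. So it is
geometrically integral, and maps onto $V$ with geometrically integral generic
fibre. Define $\Phi_0\to X$ in the same way from the $\Phi_j$.

In $\Hom_O(\mathcal C,X)$, take the component of the locus
$H^1(f^*T_X(-Z))=0$ which contains $N_0$, and remove the rest of its special
fibre. The result $\cN$ is smooth over $V_O$. It maps onto $V_O$, because $V$ is
proper.

We check that the generic fibre of $\cN\to V_O$ is geometrically integral. Let
$V'$ be the normalization of $V_O$ in the function field of $\cN$. As $\cN$ is
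smooth over $V_O$, it maps onto an open subset of $V'$ which is \'etale over
$V_O$. The special fibre of this open subset is birational to $V$ and maps onto
$V$, so it is isomorphic to $V$. It is therefore open and closed in the special
fibre of $V'$, which is connected because $O$ is henselian. Thus $V'=V_O$.

The same argument applies to the component of $\cN^\mu$ containing $\Phi_0$,
which is smooth over $X_O$. Its generic fibre determines a geometric component
$\cM$ of $\Hom(\PP^1,X)$. This component is defined over $F((s))$, hence over
$F$. So $(h_s,\cM)$ is full.

The varieties $\widetilde V$ and $\cT$ are $2$-connected. By Lemma
\ref{attach}(4), the point $((f_j),\tilde x)$ of $\widetilde N_0$ is
$n$-attached to $\widetilde\Phi_0$. Lift it to a section over $\tilde x$ by
smoothness, and apply Lemma \ref{attach}(3).
\end{proof}

\subsection{The first curve}

\begin{prop}\label{first}
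For every $n$ there are an admissible extension $K'/K$, a full pair $(h,\cM)$
over $K'$, and a map $f\in N(K')$ which is $n$-attached to $\Phi$, such that:
\begin{enumerate}
\item $d=\deg h$ and $\deg\cM$ are bounded independently of $n$;
\item $d\ge7$, $d$ is odd if $\ell$ is odd, and $h$ has Galois group $\fS_d$ over
$K'(\zeta)$;
\item $C_h$ has a 0-cycle of degree $1$ over every completion of $K'$;
\item $f(c_v)$ is rationally equivalent to $x(c_v)$ at every place above $S$;
\item if $\ell=2$, the Jacobian of $C_h$ has odd rank over $K'$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{sylow} we may assume that $\Theta$ has a closed point $\vartheta$
of $\ell$-power degree. Stratify $\Theta$ into finitely many pieces, each \'etale
over an affine space. These choices do not depend on $n$. We glue twice.

\smallskip\noindent\emph{First gluing.}
Apply Lemmas \ref{tooth} and \ref{glue} to $\vartheta$. The fibre of
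$\widetilde N^\sharp$ over $\tilde x$ is a smooth $K(s)$-scheme with a point over
$K((s^{1/e}))$. Take a smooth projective model over $K$ of the component through
this point. The model has a $K$-point, so Lemma \ref{move} applies. It gives a
curve $C'$ of level $n$ over an admissible extension, which we again call $K$.

\smallskip\noindent\emph{Second gluing.}
There are finitely many places at which $C'$ has no 0-cycle of degree $1$. At
such a place $a$ is not an $\ell$-th power, since $Z\subset C'$. So $\Theta$ has
a local point there. For each piece of $\Theta$, take the fibre over a $K$-point
of its affine space close to the images of the chosen local points lying in that
piece. We obtain closed points of $\Theta$, of bounded total degree, such that at
each of the places in question one of them has a local rational point.

Apply Lemma \ref{glue} to $C'$ and to the curves given by these points. Add a
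bounded number of copies of $\vartheta$, so that $d\ge7$ and $d$ is odd when
$\ell$ is odd. The curves of Lemma \ref{tooth} have the rational point
$(u,y)=(1,0)$. Hence, over every $K_v$, the smooth locus of the special fibre of
$\mathcal C$ has a 0-cycle of degree $1$. The same then holds for $C_{h_s}$ when
$s$ is small in a finite extension of $K_v$.

We choose the higher terms of $h_s$ by interpolation. We require that $h_1$ have
Galois group $\fS_d$ over $K(\zeta)$, and that the discriminant have a simple zero
at $s=2$. Otherwise we take $h_s$ general, of large degree in $s$ divisible by
$\ell$. The $\ell$-th powers have codimension at least $2$ among polynomials of
degree $d$. So no value of $h_s$ is geometrically an $\ell$-th power, and neither
is its leading coefficient in $s$. This remains true modulo every place outside a
finite set $\Sigma\supset S$. For $v\notin\Sigma$ and $s$ in any finite extension
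of $K_v$, the curve $y^\ell=ah_s(u)$ then has geometrically integral reduction,
after rescaling $y$ if $|s|>1$. If it is smooth, it has a 0-cycle of degree $1$
by the Lang--Weil estimates.

The $K(s)$-variety $N^\sharp$ is geometrically integral. Let $Y$ be a smooth
projective model of it over $K$, with a morphism to $\PP^1\times V$. By Lemma
\ref{glue}, $Y$ has a $K$-point above $(0,x)$. The splitting cover of $h_s$ over
$K(\zeta)(s)$ stays connected over $Y$. Lemma \ref{move}, applied to this cover
and to $\Sigma$, gives a closed point satisfying (1)--(4).

\smallskip\noindent\emph{Parity.}
Let $\ell=2$. Choose a large place $w\notin\Sigma$, with uniformizer $\varpi$.
The cover $N^\sharp$ splits over $\Phi$, and $\cM$ has smooth $K_w$-points. So
$Y$ has $K_w$-points with $s$ close to $2+\varpi$. By the last clause of Lemma
\ref{move}, we may assume that $K'$ has an odd place where the discriminant of $h$
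has valuation $1$. There the reduction is integral with one node, the component
group is trivial, and inertia acts by a transposition. Thus $C_h$ alone is
general, and Lemma \ref{odd} gives (5).
\end{proof}

\subsection{Removing the first homology}
The variety $N$ may have a large Albanese variety, which would be an isogeny
factor of the Jacobian of every curve section. The attachment of $f$ allows us to
remove it.

\begin{prop}\label{simply}
Let $N$ be a smooth projective geometrically integral $\mu$-variety of dimension
at least $2$. Let $\Phi$ be a geometrically integral component of $N^\mu$ of
positive dimension, and let $m\ge1$. There is an integer $n$ with the following
property. If $b\in N(F)$ is $n$-attached to $\Phi$, over some extension $F$ of the
ground field, then there is a smooth projective geometrically integral
$\mu$-variety $T$ over $F$ such that:
\begin{enumerate}
\item $H^1(\overline T,\Z/\ell)=0$;
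\item $T^\mu$ has a geometrically integral component;
\item there are $t_0\in T(F)$ and an equivariant morphism $T\to\Sym^rN$, with
$\ell\nmid r$, sending $t_0$ to a cycle whose class lies in $r[b]+mA_0(N_F)$.
\end{enumerate}
One integer $n$ works for all members of a family of finite type.
\end{prop}

\begin{proof}
The integer $n$ will depend only on numerical invariants of finitely many
geometric constructions. These spread out over a dense open subset of the base of
a family, so the last assertion follows by noetherian induction.

\smallskip\noindent\emph{Reduction.}
Put $H=H_1(\overline N,\widehat\Z)$, and let $H_\Phi$ be the image of
$H_1(\overline\Phi,\widehat\Z)$. Replace $N$ by an equivariant resolution of
$\Sym^{\ell+1}N$, replace $\Phi$ by the strict transform of $\Sym^{\ell+1}\Phi$,
and replace $b$ by a rational point above $(\ell+1)b$. Such a point exists by the
Lang--Nishimura lemma. The geometric fundamental group is now $H$, since resolving
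quotient singularities does not change it \cite[Theorem 7.8]{Ko93}. The subgroup
$H_\Phi$ is unchanged. Attachment is preserved, as one sees by taking the
symmetric power of $N_b$ and of its component over $\Phi$.

Let $n_0$ kill the torsion of $H$, and let $n_1$ be a multiple of $n_0$ killing the
torsion of $H/n_0H_\Phi$. The open subgroup $H'=n_1H+n_0H_\Phi$ is torsion-free,
and $H'\cap H_\Phi=n_0H_\Phi$ is saturated in $H'$. Write $n=n_1n'$, and let $N'$
be the cover corresponding to $H'$ which lies between $N_b$ and $N$. The image
$\Phi'\subset N'$ of a geometrically integral component of $N_b$ over $\Phi$ is
geometrically integral. The base point of $N'$ is $n'$-attached to it. The action
of $\mu$ has a unique lift to $N'$ fixing $\Phi'$ pointwise.

So we may assume that $H$ is torsion-free, that $H_\Phi$ is saturated, and that
$b$ is $n'$-attached, with $n'$ still to be chosen.

\smallskip\noindent\emph{Construction.}
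Let $\operatorname{alb}:N\to A$ be the Albanese map based at $b$. The image of
$\Phi$ generates a coset of an abelian subvariety $A_\Phi$. This coset is a point
$p\in(A/A_\Phi)(F)$. Pulling back multiplication by $n'$ on $A/A_\Phi$ shows that
$p$ is divisible by $n'$.

Choose a smooth geometrically integral curve section $\Delta\subset\Phi$, and an
integer $r_0>2g(\Delta)$ prime to $\ell$. Embed $N$ equivariantly by a line bundle
which is sufficiently ample in terms of $r_0$ and $\ell$. Let $O$ be the orbit of
$b$. Let $U$ be the variety of linear subspaces which contain $O$ and cut $N$
transversally in a curve $D_u$. The composite
$$A^\vee\xrightarrow{i_u}J_{D_u}\to A$$
is an isogeny $\psi$ independent of $u$. Also $A\to A/A_\Phi$ has a section up to
isogeny. Hence, for $n'$ sufficiently divisible, there is $q\in A^\vee(F)$ such
that $e=m\psi(q)$ lifts $r_0p$.

Let $j$ be a large multiple of $\ell m$, put $r=r_0+j\deg O$, and define
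$$T^\circ=\{(u,z):u\in U,\ z\in\Sym^rD_u,\
\operatorname{alb}(z)=e+j\operatorname{alb}(O)\}.$$
The point $e+j\operatorname{alb}(O)$ is the Albanese image of an invariant
geometric cycle of degree $r$, so $\mu$ acts on $T^\circ$. The kernel of
$J_{D_u}\to A$ is connected. The fibres of $T^\circ\to U$ are projective bundles
over translates of this kernel. Let $T$ be a smooth projective equivariant
compactification of $T^\circ$ mapping to $\Sym^rN$.

The classes $r_0b+jO+m\,i_u(q)$ are represented by effective divisors, because
$D_u$ contains the rational point $b$. This gives a rational section of $T\to U$,
and a point $t_0$ as in (3).

\smallskip\noindent\emph{Proof of (1).}
As $H$ is torsion-free, the first homology of a fibre of $T^\circ\to U$ is
$\ker(H_1(D_u)\to H_1(N))$. By Lefschetz theory on a general surface section blown
up at $O$, this kernel is generated by vanishing cycles, and these are conjugate
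up to sign. A cuspidal section provides two of them with intersection number
$\pm1$. By the Picard--Lefschetz formula, the monodromy coinvariants of the kernel
vanish. A class in $H^1(\overline T,\Z/\ell)$ therefore comes from $\overline U$.
Its pull-back along the rational section is unramified on a rational variety,
hence zero. This proves (1).

\smallskip\noindent\emph{Proof of (2).}
As $H_\Phi$ is saturated, the kernel of $J_\Delta\to A$ is connected. So the fibre
of $\Sym^{r_0}\Delta\to A$ over $e$ is geometrically integral. Its generic point is
a reduced cycle $z_0$ of fixed points, defined over a regular extension $F'$ of
$F$. Twist by an indeterminate $\tau$. By Bertini's theorem over $F'(\tau)$, there
is a smooth linear section of $N^\tau$ through $z_0$ and $O^\tau$. Together with
$z_0+jO^\tau$ it defines a point of $T^\tau(F'(\tau))$. This is an equivariant map
$\Spec F'(\tau^{1/\ell})\to T$. It specializes at $\tau=0$ to a fixed $F'$-point,
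and (2) follows.
\end{proof}

\subsection{The second curve}

\begin{prop}\label{second}
Let $C_1=C_h$ over an admissible field $K$ satisfy (2), (3) and (5) of Proposition
\ref{first}. Let $T$ over $K$ satisfy (1) and (2) of Proposition \ref{simply}, and
let $t_0\in T(K)$. After an admissible extension, there is a $\mu$-curve $C_2$ with
an equivariant map to $T$ sending $b_2$ to $t_0$, such that $(C_1,C_2)$ is general
with $W\cap S=\emptyset$.
\end{prop}

\begin{proof}
\emph{Step 1: a single fixed divisor.}
Replacing $T$ by $T\times\PP^1$, we may assume that $t_0$ is not fixed. At the
generic point of a geometrically integral fixed component, choose regular
parameters which are eigenfunctions, of weights $w_i\in\{1,\dots,\ell-1\}$.
Consider the monomial valuation with these weights. Its residue field is regular
over $K$, and $\mu$ acts trivially on it. After an equivariant modification centred
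in the fixed locus, there is thus a geometrically integral fixed divisor $D$.

Now replace $T$ by the projectivization of
$(\mathcal O\oplus\Omega^1_T(\log D))^{\oplus2}$. The group $\mu$ acts trivially on
the fibres of this bundle over $D$, and not by scalars on its fibres over the other
fixed points. So every fixed component other than the inverse image of $D$ now has
codimension at least $3$. We denote this inverse image by $D$ again.

If $\ell$ is odd, use Lemma \ref{sylow} to obtain a closed point of odd degree on
$D$, over an extension linearly disjoint from $K(\zeta,R_1)$. Blow it up, and call
$\mathcal E$ the exceptional divisor. This creates only isolated new fixed points.
All these modifications preserve the vanishing of $H^1$, and $t_0$ lifts to each of
them.

\smallskip\noindent\emph{Step 2: a surface.}
Cut $T/\mu$ by general very ample divisors through the image $y$ of $t_0$, down to
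a surface $Y$. It is smooth, and its inverse image $\widetilde Y\to Y$ is branched
along a smooth geometrically connected curve, still denoted $D$. By the Lefschetz
theorem for zero loci of ample vector bundles, the geometric group
$H^1(\widetilde Y,\Z/\ell)$ vanishes. So does that of $Y$, since the cover is
totally ramified along $D$.

Choose a sufficiently ample class $H$ on $Y$, and put $d_2=H\cdot D$. If $\ell$ is
odd, we take $H$ and the cutting divisors to come from classes congruent to
$\ell\mathcal E$ modulo $2$. Then $d_2\equiv\mathcal E^{\dim T-1}\cdot D\pmod2$ is
odd. If $\ell=2$, we take the cutting divisors to be even multiples of a very ample
class $H_0$, and $H=K_Y+2kH_0$ with $k$ large. The class of $D$ on $Y$ is divisible
by $2$, and the even cutting divisors contribute another factor $2$. So $4\mid d_2$.
In this case $(K_Y+H)/2$ restricts to a theta characteristic on each smooth member
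of $|H|$.

\smallskip\noindent\emph{Step 3: monodromy.}
Let $\Lambda$ be the system of members $B\in|H|$ through $y$. We work over
$\mathbb C$. The vanishing cycles span $H_1(B,\F_\ell)$ and are conjugate up to
sign. So the monodromy group on $J_B[\ell]$ is irreducible and generated by
transvections. By McLaughlin's theorems \cite{Mc1,Mc2}, it is the symplectic group
if $\ell$ is odd. If $\ell=2$, it is the orthogonal group of the theta
characteristic, or a symmetric group in which the transvections are transpositions.
A member with an $E_6$ singularity gives a subgroup $O_6^-(2)$ generated by
transvections. This is not a product of symmetric groups, which excludes the second
case. We have obtained the group $G$ of (G1). The same argument applies to the
members through two further given points.

The monodromy group on $B\cap D$ is $\fS_{d_2}$. Loops around nodal members act
trivially on $B\cap D$, and loops around members tangent to $D$ act trivially on
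$J_B[\ell]$. So the joint monodromy group is $G\times\fS_{d_2}$.

Suppose that the difference of two points $r,r'$ of $B\cap D$ is divisible by $\ell$
over the generic splitting field. Fix general $r,r'\in D$, and restrict to the
members through them. The Kummer class of $r-r'$ is inflated from the joint
monodromy group, so it vanishes because $H^1(G,J_B[\ell])=0$. Thus $r-r'$ is
divisible by $\ell$ in the Picard group of the generic member, which has a rational
point. That group is the Picard group of the blow-up of $Y$ at $y,r,r'$: the
incidence variety is a projective bundle over the blow-up, and reducible members have
codimension at least $2$. But the difference of two exceptional curves is not
divisible by $\ell$. This proves the generic form of (G2).

\smallskip\noindent\emph{Step 4: auxiliary places.}
Let $\ell=2$. Choose two large places where $C_1$ and $\widetilde Y\to Y$ have good
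reduction. At the first, choose a member whose reduction is integral with one node
off $D$, and is transversal to $D$. At the second, choose one whose reduction is
smooth and simply tangent to $D$ at one point. In each case take the member
transversal to the corresponding hypersurface of $\Lambda$.

Inertia then acts through $G\times\fS_{d_2}$ by a transvection at the first place,
and by a transposition at the second. On the $2$-adic Tate module of the Prym
variety it acts by $1+n$, where $n$ has rank $1$ and is nonzero modulo $2$. Hence
the component groups have odd order. The special fibres of the double covers are
geometrically integral. Since $G$ and $\fS_{d_2}$ each have a single nontrivial
quadratic character, (G4) holds.

Let $\ell$ be odd. We claim that over the hypersurface of members tangent to $D$,
the joint monodromy on $J_B[\ell]$ and on the $d_2-2$ simple intersection points is
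$G\times\fS_{d_2-2}$. Take a general pencil of members tangent to $D$ at a fixed
point. It meets the discriminant only at smooth points. It does so transversally,
except at the member singular at that point, where the multiplicity is $2$. Modulo
$\ell$, a transvection and its square generate the same group. Comparison with a
nearby Lefschetz pencil shows that the monodromy on $J_B[\ell]$ is $G$. The
residual system on $D$ is very ample, so the monodromy on its points is
$\fS_{d_2-2}$. The two groups have no common nontrivial quotient, which proves the
claim.

By Chebotarev's theorem for schemes, there are a large place $w$ of type $b$ for
$C_1$ and a tangent member over its residue field, whose Frobenius is a
$(d_2-2)$-cycle with no eigenvalue $\pm1$ on $J_B[\ell]$. Lift this member
transversally, so that inertia acts by a transposition. The inertia invariants of
$M_1$ are the functions of sum zero on the $d_2-2$ simple points. Frobenius has no
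eigenvalue $\pm1$ on them, since $d_2-2$ is odd and prime to $\ell$. So (G4) holds.

\smallskip
Finally, apply Hilbert's theorem with weak approximation on $\Lambda$. It gives a
member $B_2$ over $K$ which is close to the chosen local members and satisfies (G1)
and (G2). Let $C_2$ be its inverse image in $\widetilde Y$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
By taking norms, it suffices to prove the proposition over an extension of degree
prime to $\ell$. Let $m$ kill $A_0(X_F)$ for all $F$. The pairs $(N,\Phi)$ allowed by
the bounds in Proposition \ref{first}(1) form a family of finite type. After
stratifying its base, choose smooth projective equivariant compactifications of its
members. Let $n$ be the integer given by Proposition \ref{simply} for this family.

Proposition \ref{first} gives $C_1$ and $f$ for this $n$. Proposition \ref{simply},
with $b=f$, gives $(T,t_0)$. Proposition \ref{second} gives $C_2$. Compose
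$C_2\to T\to\Sym^rN$ with the evaluation $C_1\times N\dashrightarrow X$. We obtain an
invariant correspondence $\Gamma$, and at the places of $S$ we have
$$\Gamma(c_v,b_2)=r[f(c_v)]=r[x(c_v)].$$
As $\ell\nmid r$, Proposition \ref{cycles} completes the proof. \qed

\section{Proof of the main theorems}\label{s4}

\subsection{Descending a tower of fields}

\begin{prop}\label{overQ}
Theorem B holds for the varieties $X/\Q$ of \S\ref{setting}.
\end{prop}

\begin{proof}
Fix $\ell$, and let $S$ be as in \S\ref{setting}. Call a number field $K$
\emph{good} if some element of $CH_0(X_K)\otimes\Z_{(\ell)}$ has image $[x_v]$ at
every place above each $v\in S$. This property passes to finite extensions, and
descends along extensions of degree prime to $\ell$. It suffices to show that $\Q$
is good. Indeed, as $A_0(X_p)=0$ for $p\notin S$, a multiple of $([x_v])_v$ by an
integer prime to $\ell$ is then global. Varying $\ell$ gives the result.

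By Moret-Bailly's theorem \cite{MB}, $X$ has a point over a Galois extension
$K_0/\Q$, split at $S$, all of whose conjugates are close to the $x_v$ for $v\in S$.
So $K_0$ is good and totally real. Adjoin $\zeta+\zeta^{-1}$ to both fields, and
filter a Sylow $\ell$-subgroup of the Galois group. We are reduced to the following
assertion.

\emph{Let $K$ be admissible, and let $L/K$ be cyclic of degree $\ell$ and split at
$S$. If $L$ is good, so is $K$.}

By the Riemann--Roch theorem on a curve containing its support, a multiple of the
given class over $L$ is represented by a reduced effective 0-cycle $z$ of degree $r$
prime to $\ell$. The scheme $\Res_{L/K}z$ is a 0-cycle of degree $r^\ell$ on
$\Res_{L/K}X$. At a place above $v\in S$ the latter variety becomes $X^\ell$, and each
projection of the cycle has class $r^\ell[x_v]$, with $\Z_{(\ell)}$-coefficients.

Let $Y$ be the smooth geometrically integral $K$-variety of pairs $(a,x)$, where
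$a\in\Gm$ and $x:\{t^\ell=a\}\to X$. Choosing a root $c$ of $a$ defines a
geometrically connected \'etale cover $Y'\to Y$, with a map $(a,x,c)\mapsto x(c)$ to
$X$. By Kummer theory, $\Res_{L/K}X$ becomes a fibre of $Y\to\Gm$ over $K(\zeta)$.
Pushing forward from $K(\zeta)$, we obtain an effective 0-cycle $z'$ on $Y$, of degree
prime to $\ell$. At each place above $v\in S$ it lifts to a cycle on $Y'$ whose image
in $X$ has class $\deg(z')[x_v]$.

Apply Lemma \ref{move} to $z'$ and to the cover $Y'_{K(\zeta)}$. We get a point
$(a,x)$ over an admissible extension $K'$, in which $a$ is not an $\ell$-th power. By
closeness it lifts to $Y'$ at each place $u$ of $K'$ above $S$. The roots $c_u$ can be
chosen so that, for each place $w$ of $K$ above $v\in S$,
$$\sum_{u\mid w}N_{K'_u/K_w}[x(c_u)]=[K':K]\,[x_v].$$
Apply Proposition \ref{main} over $K'$, and take the norm to $K$.
\end{proof}

\subsection{Proof of Theorem B}
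It suffices to prove the theorem for a lift of $(x_v)$ to a variety mapping to $X$.

The group $\Br(\overline X)$ is finite. Choose a finite extension $k'/k$ and classes
$\beta_i\in\Br(X_{k'})$ which generate it. The family $(x_v)$ is orthogonal to their
corestrictions. So, after adding constants, we may assume that each $\beta_i$ vanishes
at $x_v$ over every completion of $k'$ above $v$. Let $X_1\to X$ be the fibre product
of the Weil restrictions, along $X_{k'}\to X$, of Severi--Brauer schemes representing
the $\beta_i$. Then $(x_v)$ lifts to $X_1$.

The geometric fibres of $X_1\to X$ are products of projective spaces, and the geometric
Picard group of the generic fibre is a permutation module. Hence $\Br(X)\to\Br(X_1)$ is
surjective, over $k$ and over $\bar k$. It follows that $\Br(\overline X_1)=0$, and that
the lifted point is orthogonal to $\Br(X_1)$.

By descent theory \cite{CTS87}, this point lifts further to a universal torsor over
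$X_1$. Let $X_2$ be a smooth projective compactification of the torsor, with a morphism
to $X_1$. It is geometrically birational to the product of $X_1$ and a torus. So it is
rationally connected, and $\Br(\overline X_2)=0$. Its geometric Picard group is freely
generated by the boundary divisors.

The variety $X_3=\Res_{k/\Q}X_2\times\PP^3$ now satisfies the hypotheses of
\S\ref{setting}, and our adelic point of $X_2$ gives one of $X_3$ over $\Q$. Proposition
\ref{overQ} provides a 0-cycle on $X_3$. Extend scalars to $k$, and push it forward to
$X_2$ and then to $X$. \qed

\subsection{Proof of Theorem A and of the corollary}
We use the following case of \cite[Theorem 8.3]{HW16}, which extends the argument of
\cite{Li}. Let $X\to C$ have rationally connected generic fibre, where $C$ is a curve
satisfying $(E)$. Suppose that, on each smooth closed fibre $X_c$, the class of every
adelic point orthogonal to $\Br(X_c)$ comes from $\widehat{CH_0(X_c)}$. Then $X$
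satisfies $(E)$.

The hypothesis on $C$ follows from $(\sha)$, and the hypothesis on the fibres from
Theorem B. This proves Theorem A for fibrations. For a rationally connected variety $X$,
apply it to $X\times\PP^1\to\PP^1$.

By \cite[Theorem A]{Li} and \cite[Remark 1.1]{Wi}, the exactness of $(E)$ implies the
assertions on 0-cycles of degree $1$, as well as the exactness of the analogous sequence
for $A_0$. The completions in that sequence may be omitted, and the product is a direct
sum, by \S\ref{conv}. This proves the corollary. \qed

\section{Some remarks on the main results}\label{s5}

\subsection{}
Theorems A and B are conditional on $(\sha)$. In the rationally connected case the
hypothesis enters only in Step 5 of the proof of Theorem \ref{twist} and in Lemma
\ref{odd}. It is applied there to Prym varieties over finite extensions of the ground
field.

\subsection{}
Liang \cite[\S4]{Li} asks whether, for a rationally connected variety, the sufficiency of
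the Brauer--Manin obstruction for weak approximation in degree $1$ over the ground field
alone implies $(E)$. Under $(\sha)$ the answer is positive, since both properties always
hold.

\subsection{}
Let $X$ be a smooth Fano complete intersection of dimension at least $3$. Then $\Br(X)$
comes from $\Br(k)$. So, under $(\sha)$, the map $A_0(X)\to\bigoplus_vA_0(X_v)$ is
surjective, and $X$ satisfies the Hasse principle and weak approximation for 0-cycles of
degree $1$.

\subsection{}
A 0-cycle of degree $1$ forces a rational point on an intersection of two quadrics, by the
theorem of Amer and Brumer \cite{Br}. The same is true on a smooth cubic surface, by the
theorem of Alexeev and Schreieder \cite{AS}. Under $(\sha)$, the Brauer--Manin obstruction
is therefore the only obstruction to the Hasse principle for rational points on del Pezzo
surfaces of degrees $3$ and $4$.

\end{document}
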